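\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\Tb}{\mathbb T}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Ss}{\mathscr S}
\newcommand{\dirac}{\boldsymbol\delta}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ve}{\varepsilon}
\newcommand{\emp}{\operatorname{emp}}

\begin{document}
\title{An h-principle for wave turbulence}
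\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which evolutions of the energy spectrum are possible in the kinetic limit of the cubic nonlinear Schr\"odinger equation (NLS) in dimension $d\geq3$. Every continuous curve of isotropic spectra with constant mass and energy is a uniform Wasserstein limit of Schwartz solutions to the wave kinetic equation. The approximating solutions are anisotropic at fine scales. By the long time derivation of Deng and Hani, every such curve is followed, to any accuracy and with probability tending to one, by NLS with suitable Gaussian data. In particular, cascades can be reversed and Sobolev norms can follow any prescribed profile. We also show that every Wasserstein continuous Lyapunov functional of the kinetic equation is a function of the conserved quantities.
\end{abstract}

\tableofcontents

\section{Introduction}
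Wave turbulence theory makes two kinds of assertions. The first is that the spectrum of a weakly nonlinear random wave field obeys a kinetic equation. The second is that this equation drives the spectrum in a definite direction, sending energy to high frequencies and mass to low frequencies.

For the cubic Schr\"odinger equation, the first assertion is a theorem of Deng and Hani \cite{DH}, valid for as long as the kinetic solution stays smooth. Their theorem transfers the dynamics of the kinetic equation to NLS, and they name energy cascades and the growth of Sobolev norms among its intended applications. The second assertion is known for exactly isotropic solutions in dimension three \cite{EV}. For general solutions, it has not been known which evolutions can occur.

In this paper we answer this question for the distribution of $|k|$, the usual observable of the theory. Up to an arbitrarily small error, \emph{every evolution allowed by the conservation laws occurs}.

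\subsection{Setup and the main result}
Let $d\geq3$. In the normalization of \cite{DH}, consider
\begin{equation}\label{nls}\tag{NLS}
(i\partial_t-\Delta)u+\alpha|u|^2u=0,\qquad x\in\Tb_L^d=[0,L]^d,
\end{equation}
where $\Delta=\frac1{2\pi}\sum_j\partial_{x_j}^2$ and $\alpha=L^{-\gamma}$, with $\gamma\in(0,1)$ fixed. Write $u=L^{-d/2}\sum_k\widehat u(t,k)e^{2\pi ik\cdot x}$, summed over $k\in(L^{-1}\Zb)^d$. The data are
\begin{equation}\label{dat}\tag{DAT}
\widehat u(0,k)=\sqrt{f_{\mathrm{in}}(k)}\,\mathfrak g_k,
\end{equation}
where the $\mathfrak g_k$ are independent standard complex Gaussians. The kinetic time is $T_{\mathrm{kin}}=1/(2\alpha^2)$.

\subsubsection{The wave kinetic equation}
The kinetic equation associated with \eqref{nls} is
\begin{equation}\label{wke}\tag{WKE}
\begin{aligned}
\partial_\tau f&=\Kc(f),\qquad f(0)=f_{\mathrm{in}},\\
\Kc(f)(k)&=\iint_{\Rb^d\times\Rb^d}\big(f_1f_2f_3+ff_1f_3-ff_2f_3-ff_1f_2\big)\,\dirac(2a\cdot b)\dd a\dd b.
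\end{aligned}
\end{equation}
Here $f=f(k)$ and $f_j=f(k_j)$, with $k_1=k+a$, $k_3=k+b$ and $k_2=k+a+b$. Thus $k,k_1,k_2,k_3$ are the vertices of a rectangle. A \emph{solution} always means a nonzero, nonnegative Schwartz solution, and $\tau_{\max}$ is its lifespan. Solutions conserve mass, momentum and energy.

For a finite nonzero measure or density $f\geq0$, let $[f]$ be its normalization to a probability measure. Fix $m\geq2$. Let $\Pc_m$ be the space of probability measures on $\Rb^d$ with finite $m$-th moment, with the Wasserstein distance $W_m$. A \emph{curve} is an element $\mu=(\mu_\tau)$ of $C([0,1];\Pc_m)$. We call it
\begin{itemize}
\item \emph{conservative} if $\int k\dd\mu_\tau$ and $\int|k|^2\dd\mu_\tau$ do not depend on $\tau$;
\item \emph{isotropic} if every $\mu_\tau$ is rotation invariant;
\item \emph{flat} if all the $\mu_\tau$ are supported in one affine hyperplane.
\end{itemize}
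Let $\Ss_m$ be the closure in $C([0,1];\Pc_m)$ of the set of curves $\tau\mapsto[f(\tau)]$, where $f$ is a solution with $\tau_{\max}>1$.

\subsubsection{The main result}
\begin{thm}\label{main}
Let $d\geq3$ and $m\geq2$.
\begin{enumerate}
\item Every curve in $\Ss_m$ is conservative.
\item $\Ss_m$ contains every finite convex combination of flat conservative curves.
\item An isotropic curve belongs to $\Ss_m$ if and only if it is conservative.
\end{enumerate}
\end{thm}

By (1) and (3), the possible limiting evolutions of the distribution of $|k|$ are exactly those with constant second moment. To state the result for \eqref{nls}, define the random spectrum
\[
\nu_L(\tau)=\Big[\sum_k|\widehat u(\tau T_{\mathrm{kin}},k)|^2\,\dirac_k\Big].
\]

\begin{thm}\label{mainnls}
Let $\mu\in\Ss_m$, for instance any isotropic conservative curve, and let $\eta>0$. There is a Schwartz function $f_{\mathrm{in}}\geq0$ with the following property. As $L\to\infty$, the problem \eqref{nls}--\eqref{dat} has a smooth solution on $[0,T_{\mathrm{kin}}]$ with probability tending to $1$, and
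\[
\Pb\big(W_m(\nu_L(\tau),\mu_\tau)<\eta\big)\to1\qquad\text{for every }\tau\in[0,1].
\]
\end{thm}

For $s>1$ let $\mathcal R_s(u)=\|u\|_{\dot H^s}\|u\|_{L^2}^{s-1}\|u\|_{\dot H^1}^{-s}$. This is the $\dot H^s$ norm measured in units of the mass and kinetic energy. By H\"older's inequality, $\mathcal R_s\geq1$.

\begin{cor}\label{sobolev}
Let $s>1$ and $\eta>0$, and let $Y:[0,1]\to[1,\infty)$ be any continuous function. There is a Schwartz function $f_{\mathrm{in}}\geq0$ such that, for every $\tau\in[0,1]$,
\[
\Pb\big(|\mathcal R_s(u(\tau T_{\mathrm{kin}}))-Y(\tau)|<\eta\big)\to1\qquad(L\to\infty).
\]
\end{cor}

The last result concerns all spectra, with no condition of isotropy or flatness.

\begin{cor}\label{lyapunov}
Let $\Phi:\Pc_m\to\Rb$ be continuous. Suppose that $\tau\mapsto\Phi([f(\tau)])$ is nondecreasing for every solution $f$. Then $\Phi(\mu)$ depends only on $\int k\dd\mu$ and $\int|k|^2\dd\mu$.
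\end{cor}

\begin{rem}
If $f$ is a solution then so is $cf(c^2\tau)$, for $c>0$. Thus the interval $[0,1]$ is only a normalization. One may prescribe the total mass instead, at the price of a linear change of time.
\end{rem}

\begin{rem}
For exactly isotropic solutions in $d=3$, the integral $\int\psi(|k|^2)f$ is nondecreasing for convex $\psi$ \cite{EV}. The solutions in Theorem \ref{main} are isotropic only in the limit, and this law is then lost completely. For example, let $\omega_R$ be the uniform probability measure on $\{|k|=R\}$. For any continuous $\theta:[0,1]\to(0,1]$, the curve
\begin{equation}\label{example}
\mu_\tau=(1-\theta(\tau))\,\dirac_0+\theta(\tau)\,\omega_{\theta(\tau)^{-1/2}}
\end{equation}
belongs to $\Ss_m$. So almost all the mass can condense near the origin while the energy goes to high frequencies. The process can then be undone, as many times as one likes.
\end{rem}

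\begin{rem}\label{limits}
The data we construct depend on $\eta$ and have structure at very small scales in $k$. Our results therefore do not contradict predictions about the late behavior of a fixed smooth spectrum. They concern only times before $\tau_{\max}$. We also do not prove that \emph{every} conservative curve belongs to $\Ss_m$.
\end{rem}

\subsection{Background and history}
The physical theory, including the Kolmogorov--Zakharov cascades, is described in \cite{ZLF,Naz}. The derivation of \eqref{wke} for short kinetic times is due to Deng and Hani \cite{DHshort}, and \cite{DH} extends it to the whole lifespan.

For isotropic solutions, Escobedo and Vel\'azquez \cite{EV} constructed global measure solutions and proved blowup, condensation and the escape of energy to infinity. Related models are treated in \cite{ST,LL}. The monotonicity for convex test functions is a basic tool of this theory, and Corollary \ref{lyapunov} shows that no weakly continuous substitute exists without symmetry. For general data there is a local theory \cite{GIT,AL}, and a global theory near Rayleigh--Jeans equilibria \cite{EM}. It is observed in \cite{EV} that, without isotropy, the collision operator has no canonical meaning on Dirac masses. Theorem \ref{main} gives a dynamical form of this obstruction: approximating a measure by smooth data does not select an evolution.

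For NLS on a fixed torus, Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} constructed solutions with arbitrarily large Sobolev growth. Unbounded orbits were found on $\Rb\times\Tb^2$ by Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV}, and recently on $\Tb^2$ by Chen \cite{Chen}. These are special solutions with small data and carefully chosen phases. Our solutions have independent random phases, and the whole history of their spectrum is prescribed. When rescaled to the unit torus they are large, and they are controlled only for a finite time. With an external control in the equation, approximate controllability results are known \cite{DN}. Here there is no control.

We use the term h-principle as in fluid dynamics \cite{DS}, although the proof involves no convex integration.

\subsection{The difficulty}
One would like to move mass between small bumps placed at the vertices of rectangles. There are two obstacles.

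First, a bump interacts with itself much faster than with other bumps. For bumps of unit mass and diameter $\ve$, the two rates are $\ve^{-2}$ and $\ve^{-1}$. Self-interaction is what causes blowup in the isotropic theory, so one expects to lose the solution before any transfer occurs.

Second, \eqref{wke} is dissipative. Four bumps on a rectangle relax to equilibrium. They do not hand over all their mass, they do not wait for a prescribed time, and they do not give the mass back.

\subsection{The strategy}\mbox{}

\smallskip
\noindent\underline{Idea 1: Needles.} We replace bumps by parallel segments of thickness $\ve$, perpendicular to the plane of the rectangles. In the coordinates $u,v$ along the segments, the resonance condition becomes $uv=O(\ve)$. This nearly degenerate hyperbola has measure of order $\log(1/\ve)$, concentrated near $u=v=0$. All interactions now have comparable rates, and self-interaction only thickens a needle. On the time scale $1/\log(1/\ve)$, the masses of the needles solve a discrete kinetic equation of the type studied by Bobylev \cite{Bob}. The mechanism is a kinetic analogue of the logarithmic time scale in \cite{HPTV}.

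\smallskip
\noindent\underline{Idea 2: Large families.} As in \cite{CKSTT}, we arrange rectangles in generations. We give each pair of parents $N\gg1$ pairs of children, all close to one prescribed pair of points. Relaxation to equilibrium then moves all but a fraction $O(1/N)$ of the mass to the children. Macroscopically this is an elastic collision, as in Kac's model \cite{Kac}, and we may choose it freely. The entropy is produced by the growing number of needles, which $W_m$ does not see.

\smallskip
\noindent\underline{Idea 3: Timers.} Each generation starts with an exponentially small amplitude. This amplitude begins to grow exponentially once the parents have received their mass. Its initial size therefore sets the time of the collision.

\smallskip
One such system lives in a hyperplane. Systems in different hyperplanes, placed in general position, do not interact at order $\log(1/\ve)$. This gives convex combinations, and hence isotropic curves.

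\subsection{Future horizons}
A natural next question is whether $\Ss_m$ is the set of all conservative curves. This seems to require a way of changing the direction of a needle. Another is whether every solution of \eqref{wke} has $\tau_{\max}<\infty$. By Corollary \ref{lyapunov}, a monotone quantity used to prove this would have to see more than the Wasserstein topology.

\section{Preparations for the proof}\label{prep}
\subsection{Notations and quoted results}
Put $n=d-1$, $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\log_+=\max(\log,0)$. We use three standard facts \cite[Theorems 4.8, 6.9, 6.15]{Vil}. The function $W_m^m$ is jointly convex. Convergence in $W_m$ is equivalent to weak convergence together with convergence of $m$-th moments. Finally,
\begin{equation}\label{tv}
W_m^m(\mu,\nu)\leq2^{m-1}\int|k|^m\dd|\mu-\nu|.
\end{equation}

We use the following two results from \cite{DH}. The first is Proposition 3.2 there, proved in Appendix C of that paper.

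\begin{prop}[\cite{DH}]\label{lwp}
For Schwartz data, \eqref{wke} has a unique maximal solution, continuous on $[0,\tau_{\max})$ with values in the Schwartz space. If $\tau_{\max}<\infty$, then $\|\langle k\rangle^{d/2}f(\tau)\|_{L^2}\to\infty$ as $\tau\to\tau_{\max}$.
\end{prop}

\begin{prop}[\cite{DH}]\label{dh}
Let $f_{\mathrm{in}}\geq0$ be Schwartz and $0<\tau_*<\tau_{\max}$. With probability tending to $1$, \eqref{nls}--\eqref{dat} has a smooth solution on $[0,\tau_*T_{\mathrm{kin}}]$. Moreover, let $D$ be a sufficiently large integer and $0\leq p\leq D$. Put $\tau=p\tau_*/D$, $B=(40d)^{D-p+1}$ and $X_k=|\widehat u(\tau T_{\mathrm{kin}},k)|^2$. There is an event $\mathfrak F$ with $\Pb(\mathfrak F)\to1$ such that, with $\Eb'=\Eb(\mathbf 1_{\mathfrak F}\,\cdot\,)$ and some $\vartheta>0$,
\begin{align*}
|\Eb'X_k-f(\tau,k)|&\leq CL^{-\vartheta}\langle k\rangle^{-B},\\
|\Eb'(X_kX_l)-(1+\mathbf 1_{k=l})\,\Eb'X_k\,\Eb'X_l|&\leq CL^{-1/6}\langle k\rangle^{-B}\langle l\rangle^{-B}.
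\end{align*}
\end{prop}

This is Theorem 1.1 and Proposition 3.9 of \cite{DH}. The last line is the bound on fourth cumulants, obtained from parts (3) and (4) of that proposition with $R=2$ by summing over the order. The first estimate also shows that \eqref{wke} preserves nonnegativity.

\subsection{Discrete systems}
\begin{df}\label{defclosed}
A finite set $S\subset\Rb^d$ is \emph{closed} if $\sigma_1-\sigma_2+\sigma_3\in S$ whenever $\sigma_1,\sigma_2,\sigma_3\in S$ and $(\sigma_1-\sigma_2)\cdot(\sigma_3-\sigma_2)=0$. For $\sigma\in S$, let $\Gamma(\sigma)$ be the set of these triples with $\sigma_1-\sigma_2+\sigma_3=\sigma$. The \emph{discrete system} on $S$ is
\begin{equation}\label{discrete}
\dot a_\sigma=\sum_{\Gamma(\sigma)}\big(a_{\sigma_1}a_{\sigma_2}a_{\sigma_3}+a_\sigma a_{\sigma_1}a_{\sigma_3}-a_\sigma a_{\sigma_2}a_{\sigma_3}-a_\sigma a_{\sigma_1}a_{\sigma_2}\big).
\end{equation}
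We identify $a$ with the measure $\sum a_\sigma\dirac_\sigma$. Its mass $|a|$ is conserved.
\end{df}

The \emph{degenerate} triples, those with $\sigma_1=\sigma$ or $\sigma_3=\sigma$, contribute zero to \eqref{discrete}.

\begin{df}\label{defgeneral}
For $1\leq i\leq I$, let $S_i$ be a closed set contained in an affine hyperplane $H_i$ with unit normal $e_i$. These sets are in \emph{general position} if:
\begin{enumerate}
\item[(P1)] $e_i\cdot e_{i'}\neq0$ for all $i,i'$;
\item[(P2)] $S_{i'}\cap H_i=\varnothing$ for $i\neq i'$;
\item[(P3)] any three distinct points of $\bigcup_iS_i$ that form a right triangle lie in the same $S_i$.
\end{enumerate}
\end{df}

\subsection{The main propositions}
\begin{prop}\label{program}
Let $\mu$ be a conservative curve supported in an affine hyperplane $H$, and let $\eta>0$. There are a closed set $S\subset H$ and a positive solution $a$ of \eqref{discrete} on $[0,1]$ such that $\sup_\tau W_m([a(\tau)],\mu_\tau)<\eta$.
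\end{prop}

\begin{prop}\label{needle}
Let $S_1,\dots,S_I$ be in general position, and let $a^i$ be a positive solution of \eqref{discrete} on $S_i$ for times in $[0,1]$. Let $\ell>0$ be sufficiently small, and let $\chi_i\in C_c^\infty((-\ell,\ell);[0,1])$ be nonzero. Put
\begin{equation}\label{limitmeasure}
\mathfrak m_s=\sum_i\sum_{\sigma\in S_i}\int_\Rb\chi_i(x)\,a^i_\sigma\big(\chi_i(x)^2s\big)\,\dirac_{\sigma+xe_i}\dd x.
\end{equation}
For small $\ve>0$ and $\Lambda=\log(1/\ve)$, there are solutions $f^\ve$ of \eqref{wke} with $\tau_{\max}>1/\Lambda$ such that
\[
\sup_{0\leq s\leq1}W_m\big([f^\ve(s/\Lambda)],[\mathfrak m_s]\big)\to0\qquad(\ve\to0).
\]
\end{prop}

\subsection{Proof of the main results}
We now deduce the results of the introduction from these two propositions and Lemma \ref{kac} below.

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) holds because momentum and energy are conserved and are continuous on $\Pc_m$.

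For (2), let $\mu=\sum_iw_i\mu^i$ with $w_i>0$ and each $\mu^i$ flat and conservative. Since $\Ss_m$ is closed, Proposition \ref{program} and convexity let us assume $\mu^i=[a^i]$, where $a^i$ is a positive solution of \eqref{discrete} on $S_i\subset H_i$.

The system \eqref{discrete} is invariant under rigid motions. Small rotations of the $S_i$ give (P1). Next translate each $S_i$ by a small vector $z_i$. Each instance of (P2) or (P3) then says that a polynomial in $(z_1,\dots,z_I)$ does not vanish. For (P3) this polynomial is
\[
(\sigma_1-\sigma_2+z_{i_1}-z_{i_2})\cdot(\sigma_3-\sigma_2+z_{i_3}-z_{i_2}),\qquad\sigma_j\in S_{i_j},
\]
where $i_1,i_2,i_3$ are not all equal and the pairs $(i_j,\sigma_j)$ are distinct. None of these polynomials is identically zero. So we may assume general position.

Take $\ell$ small, and choose the $\chi_i$ so that $|a^i|\int\chi_i=cw_i$ for one small constant $c>0$. We can arrange that $\{\chi_i\neq1\}$ carries an arbitrarily small fraction of $\int\chi_i$. Then $[\mathfrak m_s]$ is as close to $\mu_s$ as we wish, uniformly in $s$. The rescaled solutions $\Lambda^{-1/2}f^\ve(\tau/\Lambda)$ have lifespan greater than $1$. Hence $[\mathfrak m]\in\Ss_m$, and so $\mu\in\Ss_m$.

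For (3), let $\mu$ be isotropic and conservative. Then $\mu_\tau$ is the law of $R_\tau\Theta$, where $R_\tau\geq0$ and $\Theta$ is independent with law $\omega_1$. The measure $\omega_1$ is an average of uniform measures on great circles, so it is a $W_m$ limit of finite such averages $\omega'$. Replacing the law of $\Theta$ by $\omega'$ changes $\mu_\tau$ by at most $(\Eb R_\tau^m)^{1/m}W_m(\omega_1,\omega')$, and $\Eb R_\tau^m$ is bounded. The new curve is a finite convex combination of conservative curves supported in $2$-planes. These are flat because $d\geq3$, so (2) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainnls}]
Choose a solution $f$ with $\tau_{\max}>1$ and $\sup_\tau W_m([f(\tau)],\mu_\tau)<\eta/2$. Let $f_{\mathrm{in}}=f(0)$. The existence statement follows from Proposition \ref{dh}.

Fix $\tau\in(0,1]$, and choose an integer $J$ with $\tau_*:=\tau(1+1/J)<\tau_{\max}$. Let $D$ be a large multiple of $J+1$ and $p=JD/(J+1)$. Then $p\tau_*/D=\tau$, and we can make $B>m+d+1$. For $\tau=0$ take $p=0$ and any $\tau_*$.

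Let $\psi$ be continuous with $|\psi|\leq C\langle k\rangle^m$, and put $Z=L^{-d}\sum_k\psi(k)X_k$. Proposition \ref{dh} gives
\[
\Eb'Z\to\int\psi f(\tau)\dd k,\qquad\Eb'Z^2=(\Eb'Z)^2+O(L^{-d}+L^{-1/6}).
\]
Thus $Z\to\int\psi f(\tau)$ in probability. We apply this to $\psi=1$, to $\psi=|k|^m$, and to a countable dense subset of $C_c(\Rb^d)$. It follows that $W_m(\nu_L(\tau),[f(\tau)])\to0$ in probability.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sobolev}]
Take $m=2s$ and the curve \eqref{example} with $\theta=Y^{-2/(s-1)}$. Then $\int|k|^2\dd\mu_\tau=1$ and $\int|k|^{2s}\dd\mu_\tau=Y(\tau)^2$. Also
\[
\mathcal R_s(u)=\Big(\int|k|^{2s}\dd\nu_L\Big)^{1/2}\Big(\int|k|^2\dd\nu_L\Big)^{-s/2}.
\]
The quantities $(\int|k|^q\dd\nu)^{1/q}$, $1\leq q\leq m$, are Lipschitz for $W_m$. So the claim follows from Theorem \ref{mainnls}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lyapunov}]
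By continuity, $\Phi$ is nondecreasing along every curve in $\Ss_m$. Let $z,z'$ be configurations in $\Rb^d$ that differ by one collision, in the terminology of Section \ref{comb}. The curve $(1-\tau)\emp z+\tau\emp z'$ is a convex combination of constant point masses and one conservative curve supported on a rectangle. By Theorem \ref{main}, this curve and its time reversal lie in $\Ss_m$. Hence $\Phi(\emp z)=\Phi(\emp z')$.

By Lemma \ref{kac}(2) and continuity, $\Phi(\emp z)=\Phi(\emp w)$ whenever $z,w$ have the same number of points, momentum and energy, and no three points of $w$ are collinear. Lemma \ref{kac}(1) extends the equality to any two measures with the same momentum and energy.
\end{proof}

\section{Discrete systems I: Combinatorics}\label{comb}
Let $H$ be an affine subspace of dimension at least $2$, and choose an origin in it. A \emph{configuration} is a point $z\in H^M$, and $\emp z=M^{-1}\sum_j\dirac_{z_j}$. A \emph{collision} of two indices $j\neq l$ keeps $z_j+z_l$ and the other entries fixed, and replaces $z_j-z_l$ by $O(z_j-z_l)$ for an orthogonal map $O$ of $H$. It is an orthogonal linear map of $H^M$, and it preserves the momentum and energy of $\emp z$.

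\subsection{A schedule of collisions}
\begin{lem}\label{kac}
\begin{enumerate}
\item Let $\mu\in\Pc_m$ be supported in $H$ and not a point mass. For all large $M$ there is $w\in H^M$, with no three entries collinear, such that $\emp w$ has the momentum and energy of $\mu$, and $\emp w\to\mu$ as $M\to\infty$.
\item Let $M\geq3$, and let $z,w\in H^M$ have the same momentum and energy. If no three entries of $w$ are collinear, then finitely many collisions bring $z$ arbitrarily close to $w$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Take empirical measures converging to $\mu$ and perturb them to remove collinear triples. Then correct the mean and variance by a translation and a dilation, both tending to the identity.

(2) The closure of the set of configurations reachable from $z$ is compact and invariant under collisions. Let $z^*$ maximize $\sum_jz^*_j\cdot w_j$ on it. We have
\[
2(z_j^*\cdot w_j+z_l^*\cdot w_l)=(z_j^*+z_l^*)\cdot(w_j+w_l)+(z_j^*-z_l^*)\cdot(w_j-w_l).
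\]
So maximality forces $z_j^*-z_l^*=c_{jl}(w_j-w_l)$ with $c_{jl}\geq0$. Sum this around a triangle of indices. Since two sides of the corresponding triangle in $w$ are linearly independent, the three coefficients are equal. Hence all the $c_{jl}$ equal one number $c\geq0$, and $z_j^*=cw_j+z_0$ for some vector $z_0$. Comparing variances and means gives $c=1$ and $z_0=0$.
\end{proof}

Now let $\mu,H,\eta$ be as in Proposition \ref{program}. If the variance of $\mu$ is zero, then $\mu$ is a constant point mass and a one-point set $S$ suffices. We exclude this case.

\begin{lem}\label{schedule}
There are an even number $M$ and configurations $z^0,\dots,z^G\in H^M$, each obtained from the previous one by a collision, such that
\[
W_m(\emp z^g,\mu_\tau)<4\eta\qquad\text{whenever }|\tau-g/G|\leq2/G.
\]
\end{lem}
\begin{proof}
Choose $J$ so that $W_m(\mu_\tau,\mu_{\tau'})<\eta$ for $|\tau-\tau'|\leq3/J$. By Lemma \ref{kac}, there are configurations $v^0,\dots,v^J\in H^{M_0}$ with $W_m(\emp v^j,\mu_{j/J})<2\eta$, each obtained from the previous one by finitely many collisions.

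Let $B$ be a large even integer and $M=BM_0$. Start from $B$ copies of $v^0$. In phase $j=1,\dots,J$, convert the copies from $v^{j-1}$ to $v^j$, one copy at a time. Insert trivial collisions so that all phases have the same positive length.

If $g$ is in phase $j$, then $\emp z^g$ is a convex combination of $\emp v^{j-1}$, $\emp v^j$, and a third measure with weight at most $1/B$. By conservation of energy, the third measure is supported in a ball independent of $B$. For $|\tau-g/G|\leq2/G$, both $(j-1)/J$ and $j/J$ are within $3/J$ of $\tau$. Convexity gives $W_m^m(\emp z^g,\mu_\tau)\leq(3\eta)^m+C/B$, which suffices for large $B$.
\end{proof}

\subsection{Construction of the closed set}
Fix an integer $N\geq2$. We construct disjoint \emph{generations} $S^0,\dots,S^G\subset H$. The set $S^g$ will be the union of $M$ disjoint \emph{clusters} $S^g_j$. Each cluster has $N^g$ points, all within $2^{g-G}\eta$ of $z^g_j$.

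A \emph{family} consists of a \emph{couple} of points of $S^{g-1}$, called parents, and $N$ pairs of \emph{twins} in $S^g$. All these $N+1$ \emph{pairs} are diameters of one sphere in $H$.

\begin{lem}\label{closedset}
The generations can be chosen so that the following hold.
\begin{enumerate}
\item Each point of $S^g$ is a parent in exactly one family if $g<G$, and a twin in exactly one family if $g>0$. No couple is a pair of twins.
\item Any right triangle with three distinct vertices in $S=\bigcup_gS^g$ lies in a family, and its hypotenuse is a pair of that family.
\end{enumerate}
In particular, $S$ is closed.
\end{lem}
\begin{proof}
Choose for $S^0$ a set of $M$ distinct points near $z^0$ with no right triangle. Suppose $S^{g-1}$ has been constructed. Extend the two indices that collide in step $g$ to a perfect matching of $\{1,\dots,M\}$. Assign the trivial collision to the other matched indices.

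For matched indices $j,l$, form couples by a bijection between $S^{g-1}_j$ and $S^{g-1}_l$. We can avoid coupling twins: for $g=1$ there are none, and for $g\geq2$ the clusters have at least two points and each point has only one twin.

Let $\{\sigma,\sigma'\}$ be one of these couples, and let $\Sigma\subset H$ be the sphere with this diameter. Applying the assigned collision to $(\sigma,\sigma')$ gives a diameter of $\Sigma$. Its ends are within $\sqrt2\cdot2^{g-1-G}\eta$ of $z_j^g$ and $z_l^g$. We choose $N$ diameters $\{q,q'\}$ very close to this one, and put $q$ in $S_j^g$ and $q'$ in $S_l^g$. We add them one at a time, preserving (2).

At any stage, a point already chosen on $\Sigma$ belongs to the current family. Indeed, unless it is $\sigma$ or $\sigma'$, it forms a right triangle with hypotenuse $\{\sigma,\sigma'\}$. By (2) it lies in a family having this pair. Since $\sigma,\sigma'$ are not twins, that family is the current one.

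Let $c$ and $r$ be the center and radius of $\Sigma$, so that $q'=2c-q$. Up to exchanging $q$ and $q'$, a new right triangle is of one of the following kinds, where $p\neq p'$ denote old points.
\begin{itemize}
\item The vertices are $q,p,p'$, with the right angle at $p$. Then $q$ lies on a fixed hyperplane of $H$.
\item The vertices are $q,p,p'$, with the right angle at $q$. Then $q$ lies on the sphere with diameter $\{p,p'\}$. If that sphere is $\Sigma$, then $\{p,p'\}$ is a pair of the current family, and (2) allows the triangle.
\item The vertices are $q,q',p$, with the right angle at $p$. Then $p\in\Sigma$, and (2) allows the triangle.
\item The vertices are $q,q',p$, with the right angle at $q$. Then $(q-c)\cdot(p-c)=r^2$, which defines a hyperplane or the empty set.
\end{itemize}
Since $\dim\Sigma\geq1$, the forbidden positions of $q$ form a finite union of nowhere dense subsets of $\Sigma$. We avoid these, and we also avoid coincidences with old points. This completes the induction.

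Finally, the fourth vertex of a right triangle in a family is the antipode of the vertex with the right angle. It belongs to the same family, so $S$ is closed.
\end{proof}

By Lemma \ref{closedset}, the rectangles in $S$ are exactly the unions of two different pairs of one family. We look for solutions of \eqref{discrete} with $a_\sigma=b_g$ for $\sigma\in S^g$. Consider a rectangle whose diagonal through $\sigma$ has amplitude $b$, and whose other diagonal has amplitude $b'$. It gives two triples in $\Gamma(\sigma)$, which together contribute $4bb'(b'-b)$. In particular, rectangles formed by two pairs of twins contribute nothing. Thus \eqref{discrete} reduces to the chain
\begin{equation}\label{chain}
\begin{aligned}
\dot b_g&=4b_gZ_g(b),\qquad0\leq g\leq G,\\
Z_g(b)&=b_{g-1}(b_{g-1}-b_g)+Nb_{g+1}(b_{g+1}-b_g),
\end{aligned}
\end{equation}
where $b_{-1}=b_{G+1}=0$. The chain preserves positivity and conserves $\sum_gN^gb_g$. Moreover $\max_gb_g$ is nonincreasing, because $Z_g\leq0$ at a maximal index. So positive solutions are global forward in time.

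\section{Discrete systems II: Timing}
Put $t_g=g/(G+1)$ for $0\leq g\leq G+1$.

\begin{lem}\label{timing}
There is a positive solution of \eqref{chain} such that, for $0\leq g\leq G$ and $t\in[t_g,t_{g+1}]$,
\[
\sum_{|j-g|\geq2}N^jb_j(t)\leq\frac2N\sum_jN^jb_j(t).
\]
\end{lem}
\begin{proof}
Let $\beta_g=(1+N+\dots+N^g)^{-1}$, and let $\kappa_g=4\beta_{g-1}^2(t_g-t_{g-1})$ for $1\leq g\leq G$. For large $\lambda$, solve
\[
\dot b_j=4\lambda b_jZ_j(b),\qquad b_0(0)=1,\qquad b_j(0)=e^{-\lambda\kappa_j}\quad(1\leq j\leq G).
\]
Then $\sqrt\lambda\,b$ solves \eqref{chain}, so it suffices to prove the estimate for $b$. We have $0<b_j\leq1$ and $\sum_jN^jb_j=1+o(1)$ as $\lambda\to\infty$.

The functions $\xi_j^\lambda=-\lambda^{-1}\log b_j\geq0$ satisfy $\dot\xi_j^\lambda=-4Z_j(b)$, so they are uniformly Lipschitz. Along a sequence $\lambda\to\infty$ they converge uniformly on $[0,1]$ to limits $\xi_j\geq0$. We prove by induction on $g\leq G$ that
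\begin{equation}\label{induct}
\xi_j(t_g)=0\quad(j\leq g),\qquad\xi_j=\kappa_j\ \text{ on }[0,t_g]\quad(j>g).
\end{equation}
This holds for $g=0$. Assume it for $g$. Let $t^*>t_g$ be the first time at which some $\xi_j$ with $j>g$ vanishes, with $t^*=1$ if there is none. For $j>g$ we have $b_j\to0$ locally uniformly on $[t_g,t^*)$. A direct computation gives
\[
\sum_{j\leq g}N^j\dot\xi_j^\lambda=-4\sum_{j=1}^gN^j(b_{j-1}-b_j)^2-4N^{g+1}b_{g+1}(b_{g+1}-b_g).
\]
Integrate over $[t_g,t]$ with $t<t^*$. By \eqref{induct},
\[
\sum_{j\leq g}N^j\xi_j(t)+4\lim_{\lambda\to\infty}\int_{t_g}^t\sum_{j=1}^gN^j(b_{j-1}-b_j)^2=0.
\]
Both terms are nonnegative, so both vanish. Thus $\xi_j=0$ on $[t_g,t^*]$ for $j\leq g$. By conservation of mass, we also get
\begin{equation}\label{equil}
b_j\to\beta_g\quad\text{in }L^2(t_g,t)\qquad(j\leq g,\ t<t^*).
\end{equation}

Suppose $g<G$. By \eqref{equil}, $Z_{g+1}(b)\to\beta_g^2$ in $L^1(t_g,t)$, while $Z_j(b)\to0$ for $j\geq g+2$. On $[t_g,t^*]$ this gives
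\[
\xi_{g+1}(t)=\kappa_{g+1}-4\beta_g^2(t-t_g),\qquad\xi_j=\kappa_j\quad(j\geq g+2).
\]
Hence $t^*=t_{g+1}$, and \eqref{induct} holds for $g+1$.

Now let $t\in[t_g,t_{g+1}]$. For $j\geq g+2$, \eqref{induct} shows that $b_j(t)\to0$ uniformly. If $g\geq2$, use \eqref{equil} on $(t_{g-1},t_g)$ and the monotonicity of the maximum. They give $\max_jb_j(t)\leq\beta_{g-1}+o(1)$, and therefore
\[
\sum_{j\leq g-2}N^jb_j(t)\leq\frac{\beta_{g-1}}{\beta_{g-2}}+o(1)\leq\frac1N+o(1).
\]
The total mass is at least $1$, so a large $\lambda$ in the sequence gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{program}]
Take the schedule of Lemma \ref{schedule}, the set $S$ of Lemma \ref{closedset}, and the solution $a$ given by Lemma \ref{timing}. Then $[a(t)]$ is a convex combination of the uniform measures on the $S^j$, with weights proportional to $N^jb_j(t)$. The uniform measure on $S^j$ is within $\eta$ of $\emp z^j$.

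If $t\in[t_g,t_{g+1}]$ and $|j-g|\leq1$, then $|t-j/G|\leq2/G$. So these generations are within $5\eta$ of $\mu_t$. The others have total weight at most $2/N$ and lie in a ball independent of $N$. Thus $W_m^m([a(t)],\mu_t)\leq(5\eta)^m+C/N$. We take $N$ large, and recall that $\eta$ was arbitrary.
\end{proof}

\section{Needles I: The trilinear estimate}
We turn to Proposition \ref{needle}. From now on, constants may depend on everything in its statement except $\ve\in(0,1/e)$. Define
\begin{align*}
\Gc(f,g,h)(k)&=\iint f(k+a)\,g(k+a+b)\,h(k+b)\,\dirac(2a\cdot b)\dd a\dd b,\\
\Ac(f,h)(k)&=\iint f(k+a)\,h(k+b)\,\dirac(2a\cdot b)\dd a\dd b,\\
\Bc(f,g)(k)&=\iint f(k+a)\,g(k+a+b)\,\dirac(2a\cdot b)\dd a\dd b.
\end{align*}
Then $\Kc(f)=\Kc(f,f,f)$, where $\Kc(f,g,h)=\Gc(f,g,h)+f\cdot(\Ac(g,h)-2\Bc(g,h))$.

\subsection{The weight}
Let $S=\bigcup_iS_i$. For $\sigma\in S_i$ put $e_\sigma=e_i$. Since $S$ is finite and (P2) holds, we can fix $\ell_0\in(0,1)$ with the following properties.
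\begin{enumerate}
\item[(L1)] The balls $B(\sigma,3\ell_0)$, $\sigma\in S$, are disjoint.
\item[(L2)] If points $k_j\in B(\sigma_j,3\ell_0)$ satisfy $k_1-k_2+k_3=k_0$, or satisfy $(k_1-k_2)\cdot(k_3-k_2)=0$, then the $\sigma_j$ satisfy the same relation.
\item[(L3)] If $\sigma\in S_i$ and $\sigma'\notin S_i$, then $|e_\sigma\cdot(\sigma'-\sigma)|\geq20\ell_0$.
\end{enumerate}
Assume $\ell\leq\ell_0$. Writing $k=\sigma+y+xe_\sigma$ with $y\perp e_\sigma$, define
\[
\rho_\sigma(k)=|y|+h\big((|x|-\ell)_+\big),\qquad h(t)=\min(t,t^2),\qquad\rho=\min_\sigma\rho_\sigma.
\]
The function $\rho$ is Lipschitz, and $1+\rho(k)$ is comparable to $\langle k\rangle$. It measures the distance to the needles, with a quadratic scale at their ends. This choice makes it stable under the completion of rectangles.

\begin{lem}\label{geometry}
If $(k_1-k_2)\cdot(k_3-k_2)=0$, then $\rho(k_1-k_2+k_3)\leq C\max_j\rho(k_j)$.
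\end{lem}
\begin{proof}
Let $k_0=k_1-k_2+k_3$ and $r=\max_j\rho(k_j)$. If $r+\sqrt r\geq\ell_0$, the claim follows from the comparison with $\langle k\rangle$. Otherwise $k_j=\sigma_j+y_j+x_je_{\sigma_j}$, with $|y_j|\leq r$ and $|x_j|\leq\ell+\sqrt r$. By (L2), $(\sigma_1-\sigma_2)\cdot(\sigma_3-\sigma_2)=0$. By (P3) there are two cases, up to exchanging the indices $1$ and $3$.

In the first case all the $\sigma_j$ lie in one $S_i$. Then $\sigma_0=\sigma_1-\sigma_2+\sigma_3\in S_i$. The orthogonality relation gives $|(x_1-x_2)(x_3-x_2)|\leq Cr$, so one factor is $O(\sqrt r)$. Hence $|x_1-x_2+x_3|\leq\ell+C\sqrt r$, and $\rho_{\sigma_0}(k_0)\leq Cr$.

In the second case $\sigma_1=\sigma_2\in S_i$ and $\sigma_3\notin S_i$. Then $k_1-k_2=(x_1-x_2)e_i+O(r)$, while $|e_i\cdot(k_3-k_2)|\geq\ell_0$ by (L3). Orthogonality gives $|x_1-x_2|\leq Cr$. Thus $|k_0-k_3|\leq Cr$, and we use that $\rho$ is Lipschitz.
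\end{proof}

Fix $A=4d+2m$, and define
\[
V(k)=\ve^{-n}\big(1+\rho(k)/\ve\big)^{-A},\qquad\|f\|=\sup_k\frac{|f(k)|}{V(k)}.
\]
We have
\begin{equation}\label{weight}
V\leq C\sum_\sigma V_\sigma,\qquad V_\sigma(\sigma+\ve y+xe_\sigma):=\ve^{-n}\langle y\rangle^{-A/2}\langle x\rangle^{-A/2}.
\end{equation}
In particular $\int\langle k\rangle^mV\dd k\leq C$. For fixed $\ve$, the weight $V$ is comparable to $\langle k\rangle^{-A}$.

\subsection{The estimate}
\begin{prop}\label{trilinear}
We have $\|\Kc(f,g,h)\|\leq C\Lambda\|f\|\,\|g\|\,\|h\|$.
\end{prop}
\begin{proof}
By Lemma \ref{geometry}, for each rectangle $k,k_1,k_2,k_3$ there is $j\in\{1,2,3\}$ with $V(k_j)\leq CV(k)$. Hence $\Gc(V,V,V)\leq CV\cdot(\Ac(V,V)+\Bc(V,V))$. By \eqref{weight}, it suffices to prove that, uniformly in $k$ and for all $\sigma,\sigma'\in S$,
\begin{equation}\label{rate}
\iint V_\sigma(z)V_{\sigma'}(z')\,\dirac(2Q)\dd z\dd z'\leq C\Lambda.
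\end{equation}
Here $Q=(z-k)\cdot(z'-k)$ in the case of $\Ac$, and $Q=(z-k)\cdot(z'-z)$ in the case of $\Bc$.

Write $z=\sigma+\ve y+xe$ and $z'=\sigma'+\ve y'+x'e'$, where $e=e_\sigma$ and $e'=e_{\sigma'}$. Put $c=e\cdot e'$, which is nonzero by (P1). As a polynomial in $(x,x')$, $Q$ has quadratic part $uv$. Here $u=x$, and $v=cx'$ or $v=cx'-x$ in the two cases. Thus
\[
Q=(u-u_0)(v-v_0)+\Omega,
\]
where $u_0,v_0,\Omega$ depend only on $k,y,y'$. Also $\langle x\rangle^{-A/2}\langle x'\rangle^{-A/2}\leq C\langle u\rangle^{-2}\langle v\rangle^{-2}$. By Lemma \ref{hyperbola}(1), the left side of \eqref{rate} is at most
\[
C\iint\Big(1+\log_+\frac1{|\Omega|}\Big)\langle(y,y')\rangle^{-A/2}\dd y\dd y'.
\]

Since $d\geq3$, there is a unit vector $w$ orthogonal to $e$ and $e'$. In the case of $\Ac$, replace $(y,y')$ by $(y+tw,y'+tw)$. In the case of $\Bc$, replace it by $(y+tw,y')$. This changes $Q$ by $\pm\ve^2t^2+\beta t$, with $\beta$ independent of $(x,x')$. So along each such line $\Omega$ is a quadratic polynomial in $t$ with leading coefficient $\pm\ve^2$. If $t_1,t_2$ are the real parts of its roots, then
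\[
\log_+\frac1{|\Omega|}\leq2\Lambda+\log_+\frac1{|t-t_1|}+\log_+\frac1{|t-t_2|}.
\]
Use coordinates $t$ along these lines and $Y\in\Rb^{2n-1}$ orthogonal to them. Since $A/2\geq2n+2$, the weight is at most $C\langle t\rangle^{-2}\langle Y\rangle^{-2n}$. Integrating first in $t$ and then in $Y$ proves \eqref{rate}.
\end{proof}

\section{Needles II: Asymptotics and proof of Proposition \ref{needle}}
\subsection{The limit operator}
Consider families $F=(F_\sigma(y,x))_{\sigma\in S}$, where $y\in e_\sigma^\perp$, that vanish for $|x|\geq\ell$. For $\sigma\in S_i$, let $\Gamma(\sigma)$ be defined within $S_i$. Treating $x$ as a parameter, set
\begin{multline}\label{limitop}
(\Lc F)_\sigma(y)=\sum_{\Gamma(\sigma)}c_{\sigma_1\sigma_2\sigma_3}\iint\Big\{F_{\sigma_1}(y+q)F_{\sigma_2}(y+q+r)F_{\sigma_3}(y+r)\\
+F_\sigma(y)F_{\sigma_1}(y+q)\big(F_{\sigma_3}(y+r)-2F_{\sigma_2}(y+q+r)\big)\Big\}\dd q\dd r.
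\end{multline}
Here $q,r\in e_i^\perp$. The coefficient is $2$ if $\sigma_1=\sigma_2=\sigma_3$, and $1$ otherwise. The first term is a triple convolution. So $\Lc$ is a bounded cubic map for the norm $\sup\langle y\rangle^{A'}|F|$, for any $A'>n$.

Let $EF$ be the sum over $\sigma$ of the functions
\[
\sigma+\ve y+xe_\sigma\mapsto\ve^{-n}F_\sigma(y,x).
\]
Then $\|EF\|\leq C\sup\langle y\rangle^A|F|$.

\begin{prop}\label{asymptotics}
As $\ve\to0$, we have $\|\Lambda^{-1}\Kc(EF)-E\Lc F\|\to0$. The convergence is uniform over families with $|F|+|\partial_xF|\leq C\langle y\rangle^{-A-1}$.
\end{prop}
\begin{proof}
\underline{Step 1: Reductions.} Truncating $F$ to $|y|\leq R$ changes $\Lambda^{-1}\Kc(EF)$ and $E\Lc F$ by $O(1/R)$ in norm, uniformly in $\ve$. This follows from Proposition \ref{trilinear} and the boundedness of $\Lc$. So we may assume that $F$ is supported in $|y|\leq R$, and let constants depend on $R$.

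By Lemma \ref{geometry}, both functions are then supported in $\{\rho\leq C\ve\}$, where $V\geq C^{-1}\ve^{-n}$. For small $\ve$, this set is a disjoint union of tubes contained in the balls $B(\sigma,2\ell_0)$. Fix $k=\sigma+\ve y+xe_\sigma$ in one of these tubes, with $\sigma\in S_i$. It suffices to prove
\begin{equation}\label{pointwise}
\ve^n\Kc(EF)(k)=\Lambda\,(\Lc F)_\sigma(y,x)+O(1).
\end{equation}
Split each integral according to the tubes $\sigma_j$ that contain the points $k_j$ occurring in it. By (L2), a term vanishes unless $\sigma$ and these $\sigma_j$ satisfy the same orthogonality and linear relations as $k$ and the $k_j$. Call a term \emph{mixed} if some $\sigma_j\notin S_i$, and \emph{pure} otherwise. Let $x_j$ be the coordinate of $k_j$ along its needle.

\smallskip
\underline{Step 2: Mixed terms.} Consider a mixed term of $\Ac$, where $Q=(k_1-k)\cdot(k_3-k)$. By (P3) and symmetry, we may assume $\sigma_1=\sigma$ and $\sigma_3\notin S_i$. Then $|\partial_{x_1}Q|=|e_\sigma\cdot(k_3-k)|\geq\ell_0$ by (L3). The integral of $\dirac(2Q)$ in $x_1$ is therefore $O(1)$. The other rescaled variables range over bounded sets, so this term of $\Ac$ is $O(1)$.

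Consider a mixed term of $\Bc$, where $Q=(k_1-k)\cdot(k_2-k_1)$. By (P3) there are two possibilities. If $\sigma_1=\sigma$ and $\sigma_2\notin S_i$, then $|\partial_{x_1}Q|=|e_\sigma\cdot(k_2-2k_1+k)|\geq\ell_0$. If $\sigma_1=\sigma_2\notin S_i$, then $|\partial_{x_2}Q|=|e_{\sigma_1}\cdot(k_1-k)|\geq\ell_0$. Again the term is $O(1)$.

In a mixed term of $\Gc$, one of $\sigma_1,\sigma_3$ lies outside $S_i$, because $S_i$ is closed. Bounding the factor at $k_2$ by $C\ve^{-n}$ reduces it to a mixed term of $\Ac$. Since also $|EF(k)|\leq C\ve^{-n}$, all mixed terms contribute $O(1)$ to \eqref{pointwise}.

\smallskip
\underline{Step 3: Pure terms.} Since $S_i$ is closed, the pure terms of each of $\Gc$, $\Ac$ and $\Bc$ are indexed by $\Gamma(\sigma)$. For $(\sigma_1,\sigma_2,\sigma_3)\in\Gamma(\sigma)$, write
\[
a=\sigma_1-\sigma+\ve q+ue_i,\qquad b=\sigma_3-\sigma+\ve r+ve_i,\qquad q,r\in e_i^\perp.
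\]
Then $\mathrm da\dd b=\ve^{2n}\dd q\dd r\dd u\dd v$ and $a\cdot b=\Omega+uv$, where
\[
\Omega=\ve\big((\sigma_1-\sigma)\cdot r+(\sigma_3-\sigma)\cdot q+\ve\,q\cdot r\big).
\]
The contribution of this triple to the left side of \eqref{pointwise} is
\[
\iint\Big(\iint\Phi(q,r,u,v)\,\dirac(2\Omega+2uv)\dd u\dd v\Big)\dd q\dd r.
\]
Here $\Phi$ is bounded, has bounded support, and is Lipschitz in $(u,v)$, with uniform constants. Moreover $\Phi(q,r,0,0)$ is the expression in braces in \eqref{limitop}. By Lemma \ref{hyperbola}(2), the contribution equals
\[
\iint\Phi(q,r,0,0)\log_+\frac1{|\Omega|}\dd q\dd r+O(1).
\]

If $\sigma_1=\sigma_3=\sigma$, then $\Omega=\ve^2q\cdot r$, and $\log|q\cdot r|$ is locally integrable. Otherwise, say $\sigma_1\neq\sigma$. Then $\Omega/\ve$ is affine in $r$, with gradient $\sigma_1-\sigma+\ve q$ bounded away from zero. So $\log|\Omega/\ve|$ is bounded in $L^1$ on bounded sets, uniformly for small $\ve$. In both cases
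\[
\log_+\frac1{|\Omega|}=c_{\sigma_1\sigma_2\sigma_3}\Lambda+O(1)\qquad\text{in }L^1_{\mathrm{loc}}(\mathrm dq\dd r).
\]
Summing over $\Gamma(\sigma)$ proves \eqref{pointwise}.
\end{proof}

\subsection{Proof of Proposition \ref{needle}}
For each $i$, choose $\phi_i\in C_c^\infty(e_i^\perp)$ with $\phi_i\geq0$ and $\int\phi_i=1$. Consider the system
\begin{equation}\label{micro}
\partial_sP=\Lc P,\qquad P_\sigma(0,y)=a^i_\sigma(0)\phi_i(y)\quad(\sigma\in S_i).
\end{equation}
It is locally well posed for the norm $\sup\langle y\rangle^{A+1}|P|$. It preserves nonnegativity, because the convolution term is nonnegative and the other terms contain the factor $P_\sigma(y)$.

The integrals $\int P_\sigma\dd y$ solve \eqref{discrete}, since degenerate triples contribute zero whatever their coefficient. Hence $\int P_\sigma(s)\dd y=a^i_\sigma(s)$. In the convolution term, the weight $\langle y\rangle^{A+1}$ can be moved onto one of the three factors, and the other two are then estimated in $L^1$. So the weighted norm satisfies a linear differential inequality. Thus $P$ exists on $[0,1]$, and $|P|+|\partial_sP|\leq C\langle y\rangle^{-A-1}$.

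Define
\[
F_\sigma(s,y,x)=\chi_i(x)\,P_\sigma\big(\chi_i(x)^2s,y\big),\qquad\widetilde f(s)=EF(s).
\]
Since $\Lc$ is cubic, $\partial_sF=\Lc F$. Also $|F|+|\partial_xF|\leq C\langle y\rangle^{-A-1}$. Proposition \ref{asymptotics} gives, uniformly in $s\in[0,1]$,
\[
\|\widetilde f\|\leq C,\qquad\|\Lambda^{-1}\Kc(\widetilde f)-\partial_s\widetilde f\|=o(1).
\]

Let $f^\ve$ be the solution of \eqref{wke} with data $\widetilde f(0)$, which is nonnegative, smooth and compactly supported. For $s\leq1$ with $s<\Lambda\tau_{\max}$, put $D(s)=\|f^\ve(s/\Lambda)-\widetilde f(s)\|$. This function is finite and continuous by Proposition \ref{lwp}. Proposition \ref{trilinear} gives
\[
D(s)\leq o(1)+C\int_0^s\big(1+D(s')\big)^2D(s')\dd s',
\]
with $C$ independent of $\ve$. By Gronwall's inequality and a continuity argument, $D=o(1)$ uniformly on its interval of definition.

In particular $f^\ve\leq CV\leq C_\ve\langle k\rangle^{-A}$ there. The blowup criterion in Proposition \ref{lwp} then shows that $\tau_{\max}>1/\Lambda$.

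Finally, $f^\ve$, $\widetilde f$ and $\mathfrak m_s$ have the same mass, independent of $\ve$ and $s$. By \eqref{weight},
\[
\int\langle k\rangle^m|f^\ve(s/\Lambda)-\widetilde f(s)|\dd k\leq CD(s)=o(1).
\]
So $[f^\ve(s/\Lambda)]$ and $[\widetilde f(s)]$ are $o(1)$ apart, by \eqref{tv}. Moving the mass of each needle from $\sigma+\ve y+xe_\sigma$ to $\sigma+xe_\sigma$ transports $\widetilde f(s)$ to $\mathfrak m_s$. As $A>n+m$, this gives $W_m([\widetilde f(s)],[\mathfrak m_s])\leq C\ve$. The proof is complete.\qed

\appendix
\section{Integrals over hyperbolas}
\begin{lem}\label{hyperbola}
For $\Omega\neq0$, let $I(\Phi)=\iint_{\Rb^2}\Phi(u,v)\,\dirac(2\Omega+2uv)\dd u\dd v$.
\begin{enumerate}
\item If $|\Phi|\leq\langle u-u_0\rangle^{-2}\langle v-v_0\rangle^{-2}$, then $|I(\Phi)|\leq C(1+\log_+(1/|\Omega|))$, uniformly in $u_0,v_0$.
\item If $\Phi$ is Lipschitz and supported in a fixed ball, then
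\[
I(\Phi)=\Phi(0,0)\log_+\frac1{|\Omega|}+O\big(\|\Phi\|_\infty+\operatorname{Lip}\Phi\big).
\]
\end{enumerate}
\end{lem}
\begin{proof}
Splitting the hyperbola into the parts $|u|\geq|v|$ and $|v|\geq|u|$ gives
\[
I(\Phi)=\int_{|t|\geq\sqrt{|\Omega|}}\big(\Phi(t,-\Omega/t)+\Phi(-\Omega/t,t)\big)\frac{\mathrm dt}{2|t|}.
\]
The range $|t|\geq1$ contributes $O(1)$ in (1), and $O(\|\Phi\|_\infty)$ in (2). On the remaining range, $\int\mathrm dt/|t|=\log_+(1/|\Omega|)$, which proves (1). There both arguments of $\Phi$ are within $2|t|$ of the origin. So replacing $\Phi$ by $\Phi(0,0)$ costs $O(\operatorname{Lip}\Phi)$, which proves (2).
\end{proof}

\begin{thebibliography}{99}
\bibitem{AL} I. Ampatzoglou and T. L\'eger. On the optimal local well-posedness of the wave kinetic equation in $L^r$. arXiv:2511.15587.
\bibitem{Bob} A. V. Bobylev. Boltzmann-type kinetic equations and discrete models. arXiv:2312.16094.
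\bibitem{Chen} X. Chen. Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus. arXiv:2611.24906.
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao. Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation. \emph{Invent. Math.} 181 (2010), 39--113.
\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi Jr. The h-principle and the equations of fluid dynamics. \emph{Bull. Amer. Math. Soc.} 49 (2012), 347--375.
\bibitem{DHshort} Y. Deng and Z. Hani. Full derivation of the wave kinetic equation. \emph{Invent. Math.} 233 (2023), 543--724.
\bibitem{DH} Y. Deng and Z. Hani. Long time justification of wave turbulence theory. arXiv:2311.10082.
\bibitem{DN} A. Duca and V. Nersesyan. Bilinear control and growth of Sobolev norms for the nonlinear Schr\"odinger equation. arXiv:2101.12103.
\bibitem{EM} M. Escobedo and A. Menegaki. Global well-posedness near Rayleigh--Jeans equilibria for the cubic NLS wave kinetic equation. arXiv:2608.19483.
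\bibitem{EV} M. Escobedo and J. J. L. Vel\'azquez. On the theory of weak turbulence for the nonlinear Schr\"odinger equation. \emph{Mem. Amer. Math. Soc.} 238 (2015), no. 1124.
\bibitem{GIT} P. Germain, A. D. Ionescu and M.-B. Tran. Optimal local well-posedness theory for the kinetic wave equation. \emph{J. Funct. Anal.} 279 (2020), 108570.
\bibitem{HPTV} Z. Hani, B. Pausader, N. Tzvetkov and N. Visciglia. Modified scattering for the cubic Schr\"odinger equation on product spaces and applications. \emph{Forum Math. Pi} 3 (2015), e4.
\bibitem{Kac} M. Kac. Foundations of kinetic theory. \emph{Proc. Third Berkeley Symposium on Mathematical Statistics and Probability}, vol. III (1956), 171--197.
\bibitem{LL} S. Luo and J.-G. Liu. Condensation and non-condensation in the quasilinear 4-wave kinetic equation. arXiv:2610.25207.
\bibitem{Naz} S. Nazarenko. \emph{Wave Turbulence}. Springer, 2011.
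\bibitem{ST} G. Staffilani and M.-B. Tran. On the energy transfer towards large values of wavenumbers for solutions of 4-wave kinetic equations. arXiv:2407.18508.
\bibitem{Vil} C. Villani. \emph{Optimal Transport: Old and New}. Springer, 2009.
\bibitem{ZLF} V. E. Zakharov, V. S. L'vov and G. Falkovich. \emph{Kolmogorov Spectra of Turbulence I: Wave Turbulence}. Springer, 1992.
\end{thebibliography}
\end{document}
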